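\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sM}{\mathsf M}
\newcommand{\sS}{\mathsf S}
\newcommand{\sW}{\mathsf W}
\newcommand{\sX}{\mathsf X}
\newcommand{\su}{\mathsf u}
\newcommand{\sv}{\mathsf v}
\newcommand{\sz}{\mathsf z}

\begin{document}

\title{Exponential decay of correlations in the ordered phase\\ of the random field Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Ising model on $\Z^d$, $d\geq 3$, in an i.i.d.\ symmetric sub-Gaussian random field. Let $T_1$ be any temperature below the critical temperature of the pure model. We prove that if the disorder is weak enough, then for all $T\in[0,T_1]$ the finite-volume plus measures converge exponentially fast and the truncated correlations of the plus state decay exponentially. At a fixed positive temperature the bounds persist, uniformly, when a constant field $H>0$ is added, and the Gibbs measure is unique for every $H\neq 0$.
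\end{abstract}

\section{Introduction}

Fix $d\geq 3$. We write $o$ for the origin of $\Z^d$, $|x|$ for the $\ell_\infty$-norm, $\Lambda_n(x)=\{y:|y-x|\leq n\}$ and $\Lambda_n=\Lambda_n(o)$. For $\Lambda\subset\Z^d$, let $E(\Lambda)$ and $\partial\Lambda$ be the sets of nearest-neighbor edges with two endpoints and with exactly one endpoint in $\Lambda$, and let $\bar E(\Lambda)=E(\Lambda)\cup\partial\Lambda$. Given a temperature $T=1/\beta>0$, a finite set $\Lambda$, a boundary condition $\eta\in\{-1,1\}^{\Z^d}$ and a field $f\in\mathbb R^{\Z^d}$, the Ising measure on configurations $\sigma$ that equal $\eta$ off $\Lambda$ is
\begin{equation}\label{eq:ising}
\mu^\eta_{\Lambda,f}(\sigma)\propto\exp\Big(\beta\sum_{xy\in\bar E(\Lambda)}\sigma_x\sigma_y+\beta\sum_{x\in\Lambda}f_x\sigma_x\Big).
\end{equation}
At $T=0$ it is defined as the limit $T\downarrow 0$. By monotonicity, $\mu^\pm_{\Lambda_n,f}$ converges as $n\to\infty$ to a measure $\mu_f^\pm$. Expectations are denoted by $\av{\cdot}^\eta_{\Lambda,f}$ and $\av{\cdot}^\pm_f$, and $\av{\sigma_x;\sigma_y}=\av{\sigma_x\sigma_y}-\av{\sigma_x}\av{\sigma_y}$, which is nonnegative by the FKG inequality. Let $T_c$ be the critical temperature for $f=0$.

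The random field Ising model (RFIM) has $f=\eps h$, where the $h_x$ are i.i.d., symmetric, and satisfy $\E e^{th_x}\leq e^{t^2/2}$ for all real $t$. Standard normal variables and uniform signs are both allowed. Our main theorem says that at weak disorder the plus phase has a finite correlation length, at every temperature below $T_c$.

\begin{thm}\label{thm:main}
For $d\geq 3$ and $0<T_1<T_c$ there exist $\eps_0,c,C>0$ such that, for all $T\in[0,T_1]$, $\eps\in[0,\eps_0]$, $n\geq 1$ and $x,y\in\Z^d$,
\begin{gather}
\E\big[\av{\sigma_o}^+_{\Lambda_n,\eps h}-\av{\sigma_o}^+_{\eps h}\big]\leq Ce^{-cn},\label{eq:main1}\\
\E\av{\sigma_x;\sigma_y}^+_{\eps h}+\big|\mathrm{Cov}\big(\av{\sigma_x}^+_{\eps h},\av{\sigma_y}^+_{\eps h}\big)\big|\leq Ce^{-c|x-y|}.\label{eq:main2}
\end{gather}
\end{thm}

The covariance in \eqref{eq:main2} is taken over the disorder. Our second theorem treats fields with nonzero mean.

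\begin{thm}\label{thm:field}
For $d\geq 3$ and $0<T<T_c$ there exist $\eps_0,c,C>0$ such that, for all $\eps\in[0,\eps_0]$, $H>0$ and $n\geq1$,
\begin{equation}\label{eq:main3}
\E\big[\av{\sigma_o}^+_{\Lambda_n,H+\eps h}-\av{\sigma_o}^-_{H+\eps h}\big]\leq Ce^{-cn}.
\end{equation}
In particular, for every $H\neq0$ the Gibbs measure with field $H+\eps h$ is almost surely unique, and it satisfies \eqref{eq:main2} with constants independent of $H$.
\end{thm}

Imry and Ma \cite{IM} predicted that a weak random field destroys ferromagnetic order for $d=2$ and preserves it for $d\geq3$. The first prediction was proved by Aizenman and Wehr \cite{AW}. The second was proved by Imbrie \cite{Imb} at $T=0$ and by Bricmont and Kupiainen \cite{BK} at small $T$. Ding and Zhuang \cite{DZ} gave a short proof, and Ding, Liu and Xia \cite{DLX} reached every $T<T_c$ for Gaussian disorder. Together with \cite{DLX}, our theorems show that for $0<T<T_c$ and weak Gaussian disorder, phases coexist exactly at $H=0$, and the correlation length stays bounded as $H\to0$.

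Exponential decay has been established in several regimes where the RFIM is not ordered. These are strong disorder \cite{Ber,FI,CJN}, dimension two \cite{DX,AHP}, and $T>T_c$ \cite{DSS}. In all of them the influence of the worst boundary condition decays, which fails when phases coexist. For the ordered phase of the pure model, exponential decay at all $T<T_c$ is a theorem of Duminil-Copin, Goswami and Raoufi \cite{DGR}. Its proof uses random currents, which are not available for fields of both signs. With disorder, Imbrie's construction \cite{Imb} gives a nearly exponential bound on the covariance of two ground state spins. The methods of \cite{Imb,BK} need very low temperature, and \cite{DZ,DLX} do not address truncated correlations. To our knowledge, for $d=3$ the bounds \eqref{eq:main1} and \eqref{eq:main2} are new even at small $T$, and no rate of decay was known for $T$ close to $T_c$.

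Our starting point is the key idea of \cite{DLX}. Good boxes of the FK-Ising model shield the region they surround. Hence, once the spins and the field have been flipped in suitable holes as in \cite{DZ}, a set of bad boxes costs about as much as in the pure model. We apply this idea to pieces of contours, cut out at many places and on many scales at once. We also use the chaining method of \cite{Cha,FFS} and the disagreement percolation of \cite{AHP}. The results of \cite{Pis,Bod,DGR} on the pure model enter on one fixed scale. Section~\ref{sec:overview} explains the strategy, Sections~\ref{sec:proof}--\ref{sec:peierls} carry it out, and Section~\ref{sec:field} proves Theorem~\ref{thm:field}.

\section{Proof overview and preliminaries}\label{sec:overview}

\subsection{Overview of the proof}

We say that a measure is \emph{Gibbs in $\Lambda$ for $f$} if its conditional laws given the spins off $\Lambda$ are those in \eqref{eq:ising}. For a finite set $V$, define
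\begin{equation}\label{eq:rho}
\Phi(h)=\log\Big\langle e^{\beta\eps\sum_{x\in V}h_x\sigma_x}\Big\rangle^+_0,\qquad
d\rho_{V,h}=e^{\beta\eps\sum_{x\in V}h_x\sigma_x-\Phi(h)}\,d\mu_0^+ .
\end{equation}
The measure $\rho_{V,h}$ is Gibbs in every finite set for the field $\eps h\one_V$. It is a convenient reference because it has no boundary. We reduce Theorem~\ref{thm:main} to the following comparison.

\begin{prop}\label{prop:main}
For $0<T_1<T_c$ there exist $\eps_0,c,C>0$ such that the following holds for all $T\in(0,T_1]$, $\eps,H\in[0,\eps_0]$, $n\geq1$ and finite $V$. Let $(h,\sigma',\sigma'')$ have a joint law $\mathbf P$ under which, given $h$, the law of $\sigma'$ is Gibbs in $\Lambda_n$ for $H+\eps h$ and the law of $\sigma''$ is $\rho_{V,h}$. Then
$$\E\av{\sigma_o}^+_{\Lambda_n,H+\eps h}-\mathbf E\sigma'_o\leq Ce^{-cn}+2\,\mathbf P(\sigma'_x<\sigma''_x\text{ for some }x\in\Lambda_n).$$
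\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Proposition~\ref{prop:main}]
Take $H=0$, $V=\Lambda_N$ with $N\geq n$, and $\sigma'=\sigma''$. Since $\mu^+_{\Lambda_N,\eps h}$ dominates $\rho_{V,h}$, we get
$\E[\av{\sigma_o}^+_{\Lambda_n,\eps h}-\av{\sigma_o}^+_{\Lambda_N,\eps h}]\leq Ce^{-cn}$.
The constants do not depend on $T$, so this extends to $T=0$. Letting $N\to\infty$ gives \eqref{eq:main1}.

For \eqref{eq:main2} we may assume $|x-y|\geq3$. Let $n=|x-y|-1$ and $u(\eta)=\av{\sigma_x}^\eta_{\Lambda_n(x),\eps h}$, so that $u\leq u(+)$. In the plus state,
$$\av{\sigma_x;\sigma_y}=\av{(u-\av u)\sigma_y}\leq 2\av{(u-\av u)_+}\leq 2\big(u(+)-\av{\sigma_x}\big),$$
and \eqref{eq:main1} applies. For the covariance, replace the two magnetizations by their values in the boxes of radius $\lfloor|x-y|/3\rfloor$ around $x$ and $y$. These are independent, and \eqref{eq:main1} bounds the error.
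\end{proof}

We now describe the proof of Proposition~\ref{prop:main} informally. In the estimates of \cite{DZ,DLX}, the disorder pays for a contour of area $L$ with probability about $\exp(-L^{(d-2)/(d-1)})$. A contour of diameter $n$ may have area of order $n$, so this gives only a stretched exponential. For $d=3$ the loss comes from shapes such as a ball of radius $\sqrt n$ with a thin tentacle of length $n$. The disorder can pay for the ball but not for the tentacle, so we should flip the tentacle separately.

We therefore cover the region that is not in the plus phase by \emph{critical cubes}, in which this region has a small prescribed density. In such a cube it can be cut out at a cost much smaller than its surface area. This is the mechanism behind density estimates for minimal surfaces. Combined with the shielding argument of \cite{DLX}, it shows that the logarithm of the quenched probability that a cube of side $r$ is critical has mean at most $-cr^{d-1}$.

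Concentration then bounds the averaged probability by $\exp(-cr^{d-2})$. For $d=3$ this leaves no room: to reach $e^{-cn}$ the costs of all scales must be added, although the corresponding events depend on the whole field. We add them by a martingale argument with geometrically decreasing weights. Finally, away from critical cubes two independent replicas rarely disagree along a long path, and a path counting argument finishes the proof.

\subsection{FK-Ising model and Edwards--Sokal coupling}

We refer to \cite{Gri} for the facts in this subsection. From now on $T>0$ and $p=1-e^{-2\beta}$. For a finite edge set $F$ and $\omega\in\{0,1\}^F$, let $w(\omega)=\prod_{e\in F}p^{\omega_e}(1-p)^{1-\omega_e}$. Edges with $\omega_e=1$ are \emph{open}. A boundary condition $\xi$ is a partition of the vertices that touch both $F$ and its complement. The FK-Ising measure is $\phi^\xi_F(\omega)\propto w(\omega)2^{k^\xi(\omega)}$, where $k^\xi$ counts open clusters after each class of $\xi$ is contracted to a point. Conditioning on some edges gives a measure of the same form on the others. We write $\phi^\xi_\Lambda$ when $F=E(\Lambda)$. The free and wired measures $\phi^0_\Lambda$ and $\phi^1_\Lambda$ are stochastically the smallest and the largest, and $\phi=\lim_n\phi^1_{\Lambda_n}$.

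Given spins $\sigma$, open each edge whose endpoints agree with probability $p$, independently. Applied to $\mu^\eta_{\Lambda,f}$, this gives a measure $\pi^\eta_{\Lambda,f}$ on pairs $(\sigma,\omega)$, $\omega\in\{0,1\}^{\bar E(\Lambda)}$, with weights
\begin{equation}\label{eq:ES}
w(\omega)\,e^{\beta\sum_{x\in\Lambda}f_x\sigma_x}\,\one\{\sigma\text{ is constant on each open cluster}\}.
\end{equation}
Applied to $\mu^+_0$, it gives a measure $\pi^+$ that is mixing under translations. Under $\pi^+$ the edges have law $\phi$, infinite clusters have spin $+1$, and finite clusters have independent uniform spins. We extend $\rho_{V,h}$ to pairs $(\sigma,\omega)$ in the same way, and abbreviate it to $\rho_h$. Given the spins $\eta$ off $\Lambda$ and the edges off $\bar E(\Lambda)$, its conditional law is $\pi^\eta_{\Lambda,\eps h\one_V}$.

\subsection{Framework of coarse graining}\label{sec:cg}

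Let $\ell\geq2$ be an integer. A site $x$ is \emph{good} if the restriction of $\omega$ to $\Lambda_\ell(x)$ has a cluster that touches all $2d$ faces and contains every open path in $\Lambda_\ell(x)$ of diameter at least $\ell$. The spin of this cluster is the \emph{phase} of $x$. By definition,
\begin{equation}\label{eq:phase}
\text{if $x$ is good and is connected to distance $\ell$, then $\sigma_x$ is the phase of $x$.}
\end{equation}
The distinguished clusters of two adjacent good sites intersect, since a crossing of one box contains a path of diameter at least $2\ell-1$ in the other. So adjacent good sites have the same phase.

We use sans-serif letters for a second, coarse copy of $\Z^d$. For a coarse vertex $\sv$ and a coarse set $\sA$, let
$$Q_\sv=\ell\sv+\{0,\dots,\ell-1\}^d,\qquad Q_\sA=\bigcup_{\sv\in\sA}Q_\sv,\qquad P_\sv=\Lambda_{3\ell}(\ell\sv).$$
We call $\sv$ \emph{good} if all sites of $\ell\sv+\{0,\dots,\ell\}^d$ are good, and then $s(\sv)\in\{-1,1\}$ is their common phase. Otherwise $\sv$ is \emph{bad} and $s(\sv)=0$. Adjacent good vertices have the same value of $s$. The set we need to control is
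$$\sM=\{\sv:s(\sv)\neq1\}.$$

We also need to measure how close a configuration is to the plus phase near a site. Let
$$I_x(\eta)=\av{\sigma_x}^+_{\Lambda_\ell(x),0}-\av{\sigma_x}^\eta_{\Lambda_\ell(x),0}\in[0,2].$$
This is a decreasing function of the spins in $\Lambda_{\ell+1}(x)$. Given $\omega$, define $\tilde\sigma$ on $\Lambda_{\ell+1}$ as follows. Attach independent uniform signs to the clusters. Put $\tilde\sigma_y=1$ if $y$ is connected to distance $\ell$ from $y$, and otherwise let $\tilde\sigma_y$ be the sign of the cluster of $y$. Let $J(\omega)$ be the mean of $I_o(\tilde\sigma)$ over the signs. It depends only on the edges in $\Lambda_{3\ell}$.

The proof uses three large constants $C_1$, $b$ and $a$. They depend only on $d$ and are chosen in this order. Put
\begin{equation}\label{eq:g}
g=\beta+a\log\ell,\qquad r_0=\text{the smallest power of two that is at least }C_1\ell^d .
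\end{equation}
Thus $\beta\leq g$, and for large $a$ the number $e^g$ exceeds any prescribed power of $\ell r_0$. We call $\ell$ \emph{admissible} for $\beta$ if
\begin{equation}\label{eq:adm}
\max_\xi\phi^\xi_{\Lambda_{3\ell}}(\text{the coarse origin is bad})<e^{-g}\qquad\text{and}\qquad\max_\xi\phi^\xi_{\Lambda_{4\ell}}[J]<e^{-g}.
\end{equation}

\begin{lem}\label{lem:adm}
For any $a>0$ and $0<T_1<T_c$, there is a finite set of integers that contains an admissible $\ell$ for each $T\in(0,T_1]$.
\end{lem}

The proof is in Section~\ref{sec:adm}. Elsewhere in Sections~\ref{sec:proof}--\ref{sec:peierls}, $\ell$ is admissible, $C$ denotes constants depending only on $d$ (and not on $a$), and $K$ denotes constants depending only on $d$ and $\ell$. We take $\eps,H\leq\eps_0$, with $\eps_0$ small depending only on $d$ and $\ell$. By Lemma~\ref{lem:adm}, all constants are then uniform in $T\leq T_1$.

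If $F$ contains $E(P_\sv)$ for all $\sv\in\sS$, then for every $\xi$,
\begin{equation}\label{eq:bad}
\phi^\xi_F(\text{all vertices of $\sS$ are bad})\leq\exp(-7^{-d}g|\sS|).
\end{equation}
Indeed, some residue class modulo $7\Z^d$ contains at least $7^{-d}|\sS|$ vertices of $\sS$. Their boxes $P_\sv$ are disjoint, and we apply \eqref{eq:adm} in each. By taking a limit, \eqref{eq:bad} also holds for $\phi$.

\subsection{Disagreement percolation and concentration}

Declare each edge \emph{active} with probability $1-e^{-4\beta}$, independently of everything else. A \emph{disagreement path} for $(\sigma,\sigma')$ is a path of active edges with $\sigma=1$ and $\sigma'=-1$ at all its vertices. The existence of such a path is increasing in $\sigma$ and decreasing in $\sigma'$. The next identity is a form of the representation in \cite{AHP}, which builds on \cite{vdB}.

\begin{lem}\label{lem:dis}
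Let $\sigma\sim\mu^+_{\Lambda,f}$ and $\sigma'\sim\mu^\eta_{\Lambda,f}$ be independent, and let $x\in\Lambda$. The probability that a disagreement path joins $x$ to $\Lambda^c$ equals $\frac12(\av{\sigma_x}^+_{\Lambda,f}-\av{\sigma_x}^\eta_{\Lambda,f})$.
\end{lem}
\begin{proof}
Condition on $\mathcal D=\{y:\sigma_y\neq\sigma'_y\}$ and on the spins off $\mathcal D$. In the sum of the two energies, the field on $\mathcal D$ and the edges of $\partial\mathcal D$ cancel. So $\sigma$ on $\mathcal D$ is a zero-field Ising model at inverse temperature $2\beta$, with $\sigma=1$ on $\mathcal D\setminus\Lambda$. Its Edwards--Sokal edges are the active edges of $E(\mathcal D)$ whose endpoints have equal spins. Hence the conditional mean of $\frac12(\sigma_x-\sigma'_x)=\sigma_x\one\{x\in\mathcal D\}$ is the probability that these edges join $x$ to $\mathcal D\setminus\Lambda$. This is the stated event.
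\end{proof}

For a finite set $U$, let $\E_U$ denote integration over $(h_x)_{x\in U}$ with the other fields fixed. We use the following version of the bounded differences inequality (see \cite{Kon}).

\begin{lem}\label{lem:conc}
If $Y(h)$ is $\theta$-Lipschitz in each $h_x$, $x\in U$, then $\E_Ue^{Y}\leq\exp(\E_UY+\theta^2|U|)$. In particular, the variance of $Y$ under $\E_U$ is at most $2\theta^2|U|$.
\end{lem}
\begin{proof}
For one variable $h_x$ with an independent copy $h'_x$, Jensen's inequality and symmetrization give
$\E e^{Y-\E Y}\leq\E\cosh(Y(h_x)-Y(h_x'))\leq\E\cosh(\theta(h_x-h'_x))\leq e^{\theta^2}$.
In general, integrate one variable at a time. For the variance, apply the bound to $tY$ and let $t\to0$.
\end{proof}

\section{Proof of Proposition~\ref{prop:main}}\label{sec:proof}

We define critical cubes in Section~\ref{sec:critical} and show that they cover $\sM$. In Section~\ref{sec:paths} we deduce Proposition~\ref{prop:main} from two estimates.
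\begin{itemize}
\item Proposition~\ref{prop:multi} bounds the probability that several cubes of different sizes are critical. In Section~\ref{sec:scales} we reduce it to a statement about cubes of one size, which is proved in Section~\ref{sec:peierls}.
\item Proposition~\ref{prop:local} bounds the probability of the defects that let a disagreement path cross the plus phase. It is proved in Section~\ref{sec:mixing}.
\end{itemize}

\subsection{Critical cubes}\label{sec:critical}

For $R$ a power of two, a \emph{dyadic cube of side $R$} is a coarse set $\sz+\{0,\dots,R-1\}^d$ with \emph{corner} $\sz\in R\Z^d$. A \emph{cube of level $j\geq0$} is a dyadic cube $\sB$ of side $r_j=2^jr_0$. We write $\sB^*$ for the concentric cube of side $3r_j$. Cubes $\sB_1,\dots,\sB_k$ are \emph{separated} if the sets $\sB_i^*$ are disjoint. A cube $\sB$ of level $j$ is \emph{critical} if
\begin{equation}\label{eq:crit}
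|\sM\cap\sB|\geq2^{jd}\qquad\text{and}\qquad|\sM\cap\sB^*|\leq4^d\,2^{jd}.
\end{equation}
The next lemma is a stopping argument of Calder\'on--Zygmund type.

\begin{lem}\label{lem:cover}
Almost surely under $\rho_h$, for each $\sv\in\sM$ there are $j\geq0$ and a critical cube of level $j$ contained in $\Lambda_{2r_j}(\sv)$.
\end{lem}
\begin{proof}
Since $\rho_h$ has a density with respect to $\pi^+$, we may work under $\pi^+$. If the coarse origin lies on an infinite path of good vertices, its distinguished clusters are part of an infinite cluster, and it is not in $\sM$. Otherwise it is contained in or surrounded by a finite set of bad vertices that is connected for $\ell_\infty$-adjacency \cite[Lemma 2.1]{DP}. There are at most $C^m$ such sets of size $m$. By \eqref{eq:bad}, for large $a$ the coarse origin is in $\sM$ with probability less than $(5r_0)^{-d}$. By the ergodic theorem, the density of $\sM$ in $\Lambda_R(\sv)$ is almost surely less than $(5r_0)^{-d}$ for all large $R$.

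The cube $\sB_0$ of level $0$ that contains $\sv$ satisfies the first condition in \eqref{eq:crit}. Suppose that a cube $\sB_j$ of level $j$ satisfies the first condition but not the second. The set $\sB_j^*$ meets exactly $2^d$ cubes of level $j+1$. One of them, $\sB_{j+1}$, contains at least $2^{(j+1)d}$ vertices of $\sM$. Since $\sB_{j+1}$ is within distance one of $\sB_j$, induction gives $\sB_j\subset\Lambda_{2r_j}(\sv)$. So $\sM$ has density at least $(5r_0)^{-d}$ in $\Lambda_{2r_j}(\sv)$, and the procedure must stop. It stops at a critical cube.
\end{proof}

\begin{prop}\label{prop:multi}
For separated cubes $\sB_1,\dots,\sB_k$ of levels $j_1,\dots,j_k$,
$$\E\,\rho_h(\sB_1,\dots,\sB_k\text{ are critical})\leq\exp\Big(-b\sum_{i=1}^k2^{(d-2)j_i}\Big).$$
\end{prop}

\subsection{Proof of Proposition~\ref{prop:main}}\label{sec:paths}

Enlarge $\mathbf P$ by the Edwards--Sokal edges $\omega''$ of $\sigma''$, by a sample $\sigma$ of $\mu^+_{\Lambda_n,H+\eps h}$ that is independent of the rest given $h$, and by the active edges. Disagreement paths refer to $(\sigma,\sigma')$. Phases, $\sM$ and critical cubes refer to $(\sigma'',\omega'')$. Let $\mathrm{Arm}_x$ be the event that a disagreement path joins $x$ to $\Lambda_\ell(x)^c$. Let $\mathrm{Plus}_x$ be the event that all sites of $\Lambda_{4\ell}(x)$ are good and have phase $1$. A cube $\sB$ of level $0$ has
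\begin{itemize}
\item \emph{type 1} if $\sum_{x\in Q_{\sB^*}}(H+\eps|h_x|)>1/16$;
\item \emph{type 2} if it is not of type 1, and for some $x\in Q_\sB\cap\Lambda_{n-\ell-1}$ the event $\mathrm{Arm}_x$ occurs and $I_x(\sigma')\leq e^{-g/2}$;
\item \emph{type 3} if it is not of type 1, and for some $x\in Q_\sB$ the event $\mathrm{Plus}_x$ occurs and $I_x(\sigma'')>e^{-g/2}$.
\end{itemize}
A critical cube of any level has \emph{type 4}. A cube is \emph{marked} if it has at least one type.

\begin{prop}\label{prop:local}
For each of the types 1, 2 and 3, the $\mathbf P$-probability that $k$ given separated cubes of level $0$ all have this type is at most $e^{-bk}$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Suppose that separated cubes of levels $j_1,\dots,j_k$ are all marked, and assign to each one of its types. One type carries at least a quarter of $\sum_i2^{j_i}$. Since $d\geq3$, Propositions~\ref{prop:multi} and~\ref{prop:local} give
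\begin{equation}\label{eq:marked}
\mathbf P(\sB_1,\dots,\sB_k\text{ are marked})\leq\prod_{i=1}^k4e^{-b2^{j_i}/4}.
\end{equation}

We may assume $n>3\ell$. By Lemma~\ref{lem:dis}, applied conditionally on $h$ and on $\sigma'$ off $\Lambda_n$, the left side in Proposition~\ref{prop:main} is twice the probability that a disagreement path joins $o$ to $\Lambda_n^c$. It remains to bound the probability that such a path exists and $\sigma'\geq\sigma''$ on $\Lambda_n$.

On this event, let $\gamma$ be the part of the path up to its first site of norm $n-\ell-1$. Let $x\in\gamma\cap Q_\su$. Then $\mathrm{Arm}_x$ occurs and $I_x(\sigma')\leq I_x(\sigma'')$. If $\mathrm{Plus}_x$ occurs, the cube of level $0$ containing $\su$ therefore has type 1, 2 or 3. If not, $\su$ is within distance $4$ of $\sM$, and Lemma~\ref{lem:cover} applies. In both cases there is a marked cube, of some level $j$, inside $\Lambda_{3r_j}(\su)$. Choose one such cube for each $\su$ visited by $\gamma$.

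Go through the chosen cubes in order of decreasing level, and keep a cube if it is separated from all those kept before. Then each visited $\su$ is within distance $6r_j$ of the corner of a kept cube of level $j$, for some $j$. Following $\gamma$ and erasing loops, we obtain separated marked cubes with levels $j_1,\dots,j_k$ and corners $\sz_1,\dots,\sz_k$ such that
$$|\sz_1|\leq6r_{j_1},\qquad|\sz_{i+1}-\sz_i|\leq7(r_{j_i}+r_{j_{i+1}}),\qquad|\sz_k|+6r_{j_k}\geq n/\ell-3.$$
In particular $\sum_i2^{j_i}\geq m_0:=(n/\ell-3)/(14r_0)$. The corners lie in $r_0\Z^d$, so given the levels there are at most $\prod_i29^d4^{dj_i}$ choices for them. We fix $b$ so that
$$\sum_{j\geq0}4\cdot29^d\,4^{dj}\,e^{-(b/4-1)2^j}\leq\tfrac12 .$$
By \eqref{eq:marked}, such a sequence exists with probability at most $e^{-m_0}\sum_{k\geq1}2^{-k}=e^{-m_0}$.
\end{proof}

\subsection{Adding the costs of different scales}\label{sec:scales}

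The following estimate is proved in Section~\ref{sec:peierls}. It is important that it holds for all values of the field outside the cubes.

\begin{prop}\label{prop:single}
There is $c_2=c_2(d)>0$, not depending on $a$ or $b$, with the following property. Let $\sB_1,\dots,\sB_k$ be separated cubes of the same level $j$, and let $U=\bigcup_iQ_{\sB_i^*}$. For all values of $h$ off $U$,
$$\E_U\log\rho_h(\sB_1,\dots,\sB_k\text{ are critical})\leq-c_2\,g\,k\,2^{(d-1)j}.$$
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:multi}]
Let $k_j$ be the number of the given cubes that have level $j$, let $U_j$ be the union of their sets $Q_{\sB^*}$, and let $\mathcal E_j$ be the event that they are all critical. We may assume $\pi^+(\mathcal E_j)>0$. The function $Y_j(h)=\log\rho_h(\mathcal E_j)$ is nonpositive, and by \eqref{eq:rho} it is $2\beta\eps$-Lipschitz in each $h_x$.

Put $\lambda=2b/c_2$ and $t_j=\lambda2^{-j}/g$. For large $a$ we have $\sum_jt_j\leq1$, and hence
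$$\rho_h\Big(\bigcap_j\mathcal E_j\Big)\leq\exp\big(\min_jY_j\big)\leq\exp\Big(\sum_jt_jY_j\Big).$$
We integrate the field from small scales to large ones. Let
$$\Psi_i=\sum_{j\geq i}t_j\,\E_{U_0\cup\dots\cup U_{i-1}}Y_j .$$
Then $\Psi_0=\sum_jt_jY_j$, and $\Psi_i=0$ for large $i$. In each coordinate, $\Psi_i$ is Lipschitz with constant $2\beta\eps\sum_{j\geq i}t_j\leq4\eps\lambda2^{-i}$. By Proposition~\ref{prop:single} and Fubini's theorem,
$$\E_{U_i}\Psi_i\leq\Psi_{i+1}-2b\,k_i2^{(d-2)i}.$$
Since $|U_i|=(3\ell r_0)^dk_i2^{di}$, Lemma~\ref{lem:conc} gives
$$\E_{U_i}e^{\Psi_i}\leq\exp\Big(\Psi_{i+1}-\big(2b-16\eps^2\lambda^2(3\ell r_0)^d\big)k_i2^{(d-2)i}\Big).$$
For small $\eps_0$ the coefficient of $k_i2^{(d-2)i}$ is at least $b$. Iterating over $i$ completes the proof.
\end{proof}

\section{Spatial mixing within the plus phase}\label{sec:mixing}

\subsection{Proof of Lemma~\ref{lem:adm}}\label{sec:adm}

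We use three published facts about the pure model. For $d\geq3$ and $0<T<T_c$ there are $c,C>0$, depending on $d$ and $T$, such that for all $\ell,k\geq1$ and every edge $e$ at $o$,
\begin{gather}
\phi(\text{the site $o$ is not good})\leq Ce^{-c\ell},\label{eq:P1}\\
\phi(\text{the cluster of $o$ is finite and reaches distance }k)\leq Ce^{-ck},\label{eq:P2}\\
\phi^1_{\Lambda_k}(\omega_e=1)-\phi^0_{\Lambda_k}(\omega_e=1)\leq Ce^{-ck}.\label{eq:P3}
\end{gather}
The first two are due to Pisztora \cite{Pis} and Bodineau \cite{Bod}; see \cite[Sections 1.2 and 3.1]{DGR} for these formulations. The third follows from ratio weak mixing \cite[Corollary 1.4]{DGR}, by conditioning the edges around a box to be all open or all closed. Both $\phi$ and $\phi^\xi_{\Lambda_m}$ lie between $\phi^0_{\Lambda_m}$ and $\phi^1_{\Lambda_m}$. So \eqref{eq:P3} and a monotone coupling give, for $k<m$ and all $\xi$,
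\begin{equation}\label{eq:TV}
\text{the total variation distance of $\phi^\xi_{\Lambda_m}$ and $\phi$ on $E(\Lambda_{m-k})$ is at most }Cm^de^{-ck}.
\end{equation}

Fix $T\in(0,T_c)$. By \eqref{eq:P1} and \eqref{eq:TV}, the first maximum in \eqref{eq:adm} decays exponentially in $\ell$. For the second, \eqref{eq:TV} allows us to consider $\phi[J]$. Under $\pi^+$ we can take $\tilde\sigma=\sigma$ on $\Lambda_{\ell+1}$, unless some site of $\Lambda_{\ell+1}$ has a finite cluster that reaches distance $\ell$. By \eqref{eq:P2}, up to an exponentially small error $\phi[J]$ is therefore at most
$$\av{I_o}^+_0=\av{\sigma_o}^+_{\Lambda_\ell,0}-\av{\sigma_o}^+_0\leq\max_\xi\phi^\xi_{\Lambda_\ell}(o\text{ is connected to distance }\lfloor\ell/2\rfloor)-\phi(o\leftrightarrow\infty).$$
This is exponentially small by \eqref{eq:P2} and \eqref{eq:TV}. Since $e^{-g}=e^{-\beta}\ell^{-a}$, every large $\ell$ is admissible. For fixed $\ell$, both sides of the strict inequalities \eqref{eq:adm} are continuous in $\beta$. So this $\ell$ stays admissible at nearby temperatures.

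Next take $\ell=2$. Under any boundary condition, an edge is closed with probability at most $2e^{-2\beta}$. If all edges of $\Lambda_{3\ell}$ are open, then the coarse origin is good and $J=0$. So both maxima are at most $C(d)e^{-2\beta}$, and $\ell=2$ is admissible for all small $T$. The lemma follows by compactness. \qed

\subsection{Proof of Proposition~\ref{prop:local}}

For type 1 the events are independent. By Markov's inequality each has probability at most $32(3\ell r_0)^d\eps_0\leq e^{-b}$.

For types 2 and 3, fix $h$ such that none of the cubes has type 1, and fix a site $x\in Q_\sB$ for each cube $\sB$. The boxes $\Lambda_{5\ell+1}(x)$ lie in the disjoint sets $Q_{\sB^*}$. We show that the event required at $x$ has probability at most $e^{-g/4}$, conditionally on the events at the other sites. Summing over the sites then gives the bound $((\ell r_0)^de^{-g/4})^k$, which is at most $e^{-bk}$ for large $a$.

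\smallskip\noindent\emph{Type 2.} Condition on $\sigma,\sigma'$ off $\Lambda_\ell(x)$ and on the active edges off $\bar E(\Lambda_\ell(x))$. This determines $I_x(\sigma')$. Removing the field in $\Lambda_\ell(x)$ from both replicas changes probabilities by a factor at most $e^{4\beta/16}\leq e^{g/4}$. Raising the boundary condition of $\sigma$ to plus makes $\mathrm{Arm}_x$ more likely. By Lemma~\ref{lem:dis}, the conditional probability of $\mathrm{Arm}_x$ is at most $e^{g/4}I_x(\sigma')$. This is at most $e^{-g/4}$ when $I_x(\sigma')\leq e^{-g/2}$.

\smallskip\noindent\emph{Type 3.} Let $D=\Lambda_{5\ell}(x)$. Condition on $\sigma''$ off $D$ and on $\omega''$ off $\bar E(D)$. Removing the field in $D$ costs a factor at most $e^{g/8}$. By Markov's inequality, it suffices to prove that for every $\eta$,
\begin{equation}\label{eq:plus}
\pi^\eta_{D,0}\big[I_x(\sigma)\one_{\mathrm{Plus}_x}\big]\leq e^{-g}.
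\end{equation}
Let $\omega_0$ be the restriction of $\omega$ to $\bar E(D)\setminus E(\Lambda_{4\ell}(x))$. Call a cluster of $\omega_0$ \emph{long} if it is not contained in $D$. Condition on $\omega_0$ and on the spins of its long clusters. If $\mathrm{Plus}_x$ is still possible, then by \eqref{eq:phase} all long clusters that meet $\Lambda_{4\ell}(x)$ have spin $1$. The indicator in \eqref{eq:ES} then forbids no configuration of the remaining edges. These edges thus have law $\phi^\xi_{\Lambda_{4\ell}(x)}$ for some $\xi$, and the clusters of $\omega$ contained in $D$ have independent uniform spins. On $\mathrm{Plus}_x$, by \eqref{eq:phase} again, $\sigma$ agrees on $\Lambda_{\ell+1}(x)$ with the configuration $\tilde\sigma$ of Section~\ref{sec:cg}, centered at $x$ and built from these spins. So \eqref{eq:plus} follows from \eqref{eq:adm}. \qed

\section{Localizing the Peierls argument}\label{sec:peierls}

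In this section we prove Proposition~\ref{prop:single}. Fix the cubes $\sB_1,\dots,\sB_k$, with $k\geq1$, and write
$$r=r_j,\qquad\sB^*=\bigcup_i\sB_i^*,\qquad L_0=\tfrac18k2^{(d-1)j}.$$
For a coarse set $\sS$, let $\sS^{(t)}$ be the set of vertices within distance $t$ of $\sS$. We shall resample the edges near a set $\sS$, cut them near a small subset $\sX$, and flip a set $\sA$.

\begin{definition}\label{def:triple}
A \emph{Peierls triple} is a triple $\tau=(\sS,\sX,\sA)$ of subsets of $\sB^*$ such that
\begin{enumerate}[(i)]
\item $|\sS|\geq L_0$, $\sX\subset\sS$ and $|\sX|\leq4^{d+4}|\sS|/r_0$;
\item $\sS^{(5)}\subset\sB^*$, and every edge of $\partial\sA$ has an endpoint in $\sS$;
\item for each power of two $R\leq r$, the set $\sS$ meets at most $r_0^{d+1}|\sS|R^{-1/2}$ dyadic cubes of side $R$.
\end{enumerate}
A configuration $(\sigma,\omega)$ \emph{realizes} $\tau$ if all vertices of $\sS\setminus\sX$ are bad, and there is a function $\chi:\sS^{(5)}\to\{-1,1\}$, taking equal values at adjacent vertices, such that
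\begin{equation}\label{eq:realize}
s(\su)=\chi(\su)(-1)^{\one_\sA(\su)}\quad\text{for all }\su\in(\sS\setminus\sX)^{(3)}\setminus\sS.
\end{equation}
\end{definition}

Condition (iii) replaces the connectivity of a contour in the counting arguments.

\subsection{Cutting out the minority phase}

\begin{lem}\label{lem:geom}
If $\sB_1,\dots,\sB_k$ are critical, then the configuration realizes a Peierls triple.
\end{lem}
\begin{proof}
\emph{The cut.} Take $C_1\geq12$. The shells $\sB_i^{(t)}\setminus\sB_i^{(t-3)}$, for $t=3,6,\dots,3\lfloor r/6\rfloor$, are disjoint subsets of $\sB_i^*$, and there are at least $r/12$ of them. By \eqref{eq:crit}, one of them, with $t=t_i$, contains at most $12\cdot4^d2^{(d-1)j}/r_0$ vertices of $\sM$. Let $\sX'$ be the set of vertices of $\sM$ in the chosen shells, so that $|\sX'|\leq4^{d+4}L_0/r_0$. Put
$$\sW=\bigcup_i\sB_i^{(t_i)},\qquad\sM'=\sM\cap\sW,\qquad\sS'=\sX'\cup\{\text{bad vertices of }\sW\}.$$
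Consider an edge from $\su\in\sM'$ to $\sv\notin\sM'$. If $\sv\notin\sW$, then $\su\in\sX'$. If $\sv\in\sW$, then $s(\sv)=1\neq s(\su)$, so $\su$ is bad. In both cases $\su\in\sS'$.

\emph{Contours.} Split $\sS'$ into components, joining vertices at distance at most $5$. Each component $\Gamma$ lies in one box $\sB_i^{(t_i)}$. Let $\partial_\Gamma$ be the set of edges of $\partial\sM'$ whose endpoint in $\sM'$ belongs to $\Gamma$. A unit square contains an even number of edges of $\partial\sM'$, and they all belong to the same $\partial_\Gamma$. As unit squares generate all cycles, $\partial_\Gamma=\partial\sA_\Gamma$ for a unique finite set $\sA_\Gamma$. The indicator of $\sA_\Gamma$ is constant off $\sB_i^{(t_i)}$, so $\sA_\Gamma\subset\sB_i^{(t_i)}$. The symmetric difference of all the $\sA_\Gamma$ is $\sM'$. The isoperimetric inequality
\begin{equation}\label{eq:iso}
|\sA|^{(d-1)/d}\leq|\partial\sA|/(2d)
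\end{equation}
gives $|\sA_\Gamma|\leq|\Gamma|^2$.

\emph{Discarding small components.} Let $m=k2^{dj}$, so that $|\sM'|\geq m$. Let $n_q$ be the number of components of size $q$, and let $q_*$ be the least $q$ with $n_q\geq mq^{-4}/4$. Then
$$\sum_{|\Gamma|<q_*}|\sA_\Gamma|\leq\frac m4\sum_{q\geq1}q^{-2}<\frac m2 ,$$
which shows in particular that $q_*$ is finite. Let $\sS$ be the union of the components of size at least $q_*$, let $\sA$ be the symmetric difference of their sets $\sA_\Gamma$, and let $\sX=\sX'\cap\sS$. Condition (ii) holds by construction, and $|\sA\cap\sM'|\geq m/2$.

\emph{Condition (i).} Let $y_i=|\sA\cap\sM'\cap\sB_i^*|$. By \eqref{eq:iso} applied to $\sA\cap\sB^*_i$, we have $y_i^{(d-1)/d}\leq|\sS\cap\sB_i^*|$. By \eqref{eq:crit}, $y_i^{1/d}\leq4\cdot2^j$. Hence $m/2\leq\sum_iy_i\leq4\cdot2^j|\sS|$. This says that $|\sS|\geq L_0$, and the bound on $|\sX|$ follows.

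\emph{Condition (iii).} A component of size $q$ meets at most $C(q/R+1)$ dyadic cubes of side $R$. To see this, cut a tour of a spanning tree into pieces of $R$ steps. If $q_*\geq R^{1/2}$, it follows that $\sS$ meets at most $C|\sS|R^{-1/2}$ cubes. If $q_*<R^{1/2}$, then $|\sS|\geq q_*n_{q_*}\geq mR^{-3/2}/4$. In this case the total number of dyadic cubes of side $R$ in $\sB^*$ is
$$(3r_0)^dmR^{-d}\leq4(3r_0)^d|\sS|R^{-1/2}.$$
Both bounds imply (iii) when $C_1$ is large.

\emph{Realization.} The vertices of $\sS\setminus\sX$ are bad. Put $\chi(\su)=-1$ on $\sM'\triangle\sA$ and $\chi(\su)=1$ elsewhere. Every edge of $\partial(\sM'\triangle\sA)$ has an endpoint in a discarded component, hence outside $\sS^{(5)}$. So $\chi$ takes equal values at adjacent vertices of $\sS^{(5)}$. Finally, let $\su\notin\sS$ be within distance $3$ of $\sv\in\sS\setminus\sX$. Since $\sv$ is not in a chosen shell, $\su\in\sW$. Also $\su\notin\sS'$, as otherwise it would be in the component of $\sv$. So $\su$ is good and $s(\su)=(-1)^{\one_{\sM'}(\su)}$, which is \eqref{eq:realize}.
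\end{proof}

\subsection{Shielding and flipping}

For a Peierls triple $\tau$, let $D=Q_{\sS^{(5)}}$, let $h^\sA$ be the field obtained by changing the sign of $h$ on $Q_\sA$, and put
$$\Xi_\tau(h)=\Phi(h^\sA)-\Phi(h)+2\beta\eps\sum_{x\in D}|h_x|.$$
The next lemma is our form of the shielding argument of \cite{DLX}. Let $c_1=7^{-d}/2$.

\begin{lem}\label{lem:flip}
For every $h$ and every Peierls triple, $\rho_h(\tau\text{ is realized})\leq\exp(-c_1g|\sS|+\Xi_\tau(h))$.
\end{lem}
\begin{proof}
Let $\mathcal E$ be the event that $\tau$ is realized. Take a box $\Lambda$ that contains $V$, $Q_{\sB^*}$ and all spins and edges on which $\mathcal E$ depends. Fix a boundary condition $\eta$. Write $Z_f(\mathcal E)$ for the sum of the weights \eqref{eq:ES} over $\mathcal E$, and $Z_f$ for the full sum. We claim that
\begin{equation}\label{eq:claim}
Z_f(\mathcal E)\leq e^{-c_1g|\sS|}Z_{f^\sA}\qquad\text{whenever $f=0$ on $D$.}
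\end{equation}
For $f=\eps h\one_V$, the same inequality then holds with the extra factor $\exp(2\beta\eps\sum_{x\in D}|h_x|)$. Dividing by $Z_0$ and averaging over $\eta\sim\mu_0^+$ gives the lemma.

To prove \eqref{eq:claim}, define the edge sets
$$G=\bigcup_{\sv\in\sX}E(P_\sv),\qquad F=\bigcup_{\sv\in\sS}E(P_\sv)\setminus G.$$
Let $\omega_0$ be the restriction of $\omega$ to $\bar E(\Lambda)\setminus(F\cup G)$. As before, a cluster of $\omega_0$ is \emph{long} if it is not contained in $D$. Let $\zeta$ record the spins of the long clusters, which cover $\Lambda\setminus D$. By condition (ii), $\partial Q_\sA\subset F\cup G$. So each cluster of $\omega_0$ is contained in $Q_\sA$ or disjoint from it, and we may define $\zeta^\sA$ by flipping the long clusters in $Q_\sA$. For $\omega_1\in\{0,1\}^F$, let $\kappa(\omega_1)$ be the number of clusters of $\omega_0\cup\omega_1$ that are contained in $D$. Put
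$$\mathcal Z(\omega_0,\zeta)=w(\omega_0)\,e^{\beta\sum_{x\in\Lambda\setminus D}f_x\zeta_x}\sum_{\omega_1}w(\omega_1)2^{\kappa(\omega_1)}.$$
After normalization, the terms of the last sum form a measure $\phi^\xi_F$, where $\xi$ is induced by $\omega_0$ with all long clusters wired together. Now fix a pair $(\omega_0,\zeta)$ that arises from some configuration in $\mathcal E$.

\emph{Upper bound before the flip.} Drop the constraints in \eqref{eq:ES} that come from edges of $G$, and sum over these edges. Given $\omega_1$, at most $2^{\kappa(\omega_1)}$ spin configurations remain. At least $|\sS|-13^d|\sX|$ vertices $\sv\in\sS$ are at distance $7$ or more from $\sX$. They satisfy $E(P_\sv)\subset F$, and they are bad on $\mathcal E$. By \eqref{eq:bad}, the pair $(\omega_0,\zeta)$ contributes to $Z_f(\mathcal E)$ at most
\begin{equation}\label{eq:upper}
\exp\big(-7^{-d}g(|\sS|-13^d|\sX|)\big)\,\mathcal Z(\omega_0,\zeta).
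\end{equation}

\emph{Lower bound after the flip.} Let $x\in Q_\su$ be an endpoint of an edge of $F$ that lies in a long cluster. Then $x\in P_\sv$ for some $\sv\in\sS\setminus\sX$, so $|\su-\sv|\leq3$ and $\Lambda_\ell(x)\subset D$. Some edge at $x$ is open in $\omega_0$, so $\su\notin\sS$. In the configuration of $\mathcal E$ that produced $(\omega_0,\zeta)$, the vertex $\su$ is good by \eqref{eq:realize}, and $x$ is connected to distance $\ell$. By \eqref{eq:phase} and \eqref{eq:realize}, $\zeta^\sA_x=\chi(\su)$.

A path that joins two long clusters through edges of $F$ and clusters that are not long stays in $D$, and $\chi$ is constant along it. So no $\omega_1$ joins two long clusters on which $\zeta^\sA$ differs. If all edges of $G$ are closed, every $\omega_1$ is therefore compatible with exactly $2^{\kappa(\omega_1)}$ spin configurations extending $\zeta^\sA$. Since $f^\sA_x\zeta^\sA_x=f_x\zeta_x$, the pair $(\omega_0,\zeta^\sA)$ contributes to $Z_{f^\sA}$ at least
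\begin{equation}\label{eq:lower}
(1-p)^{|G|}\mathcal Z(\omega_0,\zeta)\geq\exp\big(-2gd(7\ell)^d|\sX|\big)\,\mathcal Z(\omega_0,\zeta).
\end{equation}

By condition (i), $\ell^d|\sX|\leq4^{d+4}|\sS|/C_1$. We fix $C_1$ so large that the ratio of \eqref{eq:upper} to \eqref{eq:lower} is at most $e^{-c_1g|\sS|}$. The map $(\omega_0,\zeta)\mapsto(\omega_0,\zeta^\sA)$ is injective, so summing proves \eqref{eq:claim}.
\end{proof}

\subsection{Influence of the disorder}

Let $\mathfrak T(L)$ be the set of Peierls triples with $|\sS|\leq L$. The next proof follows the chaining scheme of \cite{Cha,FFS}, applied to free energies as in \cite{DZ}.

\begin{lem}\label{lem:chain}
Let $L\geq L_0$ be such that $\mathfrak T(L)$ is nonempty. Then
$$|\mathfrak T(L)|\leq\ell^{CL}\qquad\text{and}\qquad\E_U\max_{\tau\in\mathfrak T(L)}\Xi_\tau\leq K\beta\eps L.$$
\end{lem}
\begin{proof}
Below, $R$ ranges over the powers of two in $[1,r]$. Since $d\geq3$,
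\begin{equation}\label{eq:k}
1\leq k\leq8L\,4^{-j}=8Lr_0^2r^{-2}.
\end{equation}

\emph{Counting triples.} Let $\mathcal S_R$ be the collection of dyadic cubes of side $R$ that meet $\sS$. Let $N_R$ be the number of values it takes on $\mathfrak T(L)$. Both $|\mathcal S_r|$ and $\log N_r$ are at most $3^dk$. Given $\mathcal S_{2R}$, there are at most $2^{2^d|\mathcal S_{2R}|}$ choices for $\mathcal S_R$. By condition (iii),
\begin{equation}\label{eq:NR}
\log N_R\leq3^dk+2^dL\sum_{i\geq1}\min\big\{1,\,r_0^{d+1}(2^iR)^{-1/2}\big\}.
\end{equation}
For $R=1$ this is at most $CL\log r_0\leq CL\log\ell$. Given $\sS$, there are at most $2^L$ choices for $\sX$ and $2^{2dL}$ choices for $\partial\sA$, which determines $\sA$. This proves the first bound. Since $D\subset U$, Jensen's inequality also gives
$$\E_U\max_\tau\sum_{x\in D}|h_x|\leq\log|\mathfrak T(L)|+(11\ell)^dL\log\E e^{|h_o|}\leq KL.$$

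\emph{Approximating $\sA$.} Let $\sA_R$ be the union of the dyadic cubes of side $R$ that have more than half of their vertices in $\sA$, and put $\sA_{2r}=\emptyset$. Then $\sA_1=\sA$ and $\sA_R\subset\sB^*$. For a box $\mathsf P$ with sides at most $2R$, joining pairs of vertices by coordinate paths gives the Poincar\'e inequality
\begin{equation}\label{eq:poincare}
\min\{|\mathsf P\cap\sA|,|\mathsf P\setminus\sA|\}\leq CR\,|\partial\sA\cap E(\mathsf P)|.
\end{equation}
Since $|\partial\sA|\leq2dL$, we get $|\sA_R\triangle\sA|\leq CRL$. Also $|\sA_r|\leq|\sB^*|\leq KrL$. Hence
\begin{equation}\label{eq:diff}
|\sA_R\triangle\sA_{2R}|\leq KRL\qquad\text{for all }R.
\end{equation}

\emph{Counting approximations.} The set $\sA_R$ is determined by its \emph{boundary pairs}. These are the pairs of face-adjacent dyadic cubes of side $R$, exactly one of which is in $\sA_R$. By \eqref{eq:poincare}, the union of such a pair contains at least $R^{d-1}/C$ edges of $\partial\sA$. So there are at most $CLR^{-2}$ boundary pairs, and each has a member that meets $\sS$.

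Let $R'=\min\{R^4,r\}$. Both $|\mathcal S_{R'}|$ and $\log N_{R'}$ are at most $KLR^{-2}$. For $R'=r$ this follows from \eqref{eq:k}, and for $R'=R^4$ from condition (iii), \eqref{eq:k} and \eqref{eq:NR}. Given $\mathcal S_{R'}$, there are at most $2dR^{3d}|\mathcal S_{R'}|$ candidates for boundary pairs. So for some integer $m\leq KLR^{-2}$, we choose at most $m$ pairs among at most $mR^{3d}$, which can be done in at most $(eR^{3d})^m$ ways. (Rounding $m$ up is harmless, because $LR^{-2}\geq1/(8r_0^2)$ by \eqref{eq:k}.) We conclude that
\begin{equation}\label{eq:entropy}
\text{the pair $(\sA_R,\sA_{2R})$ takes at most }\exp\big(KLR^{-2}\log(2R)\big)\text{ values.}
\end{equation}

\emph{Chaining.} Consider $\Delta=\Phi(h^{\sA_R})-\Phi(h^{\sA_{2R}})$ as a function of the field on $Q_{\sA_R\triangle\sA_{2R}}\subset U$. It is $2\beta\eps$-Lipschitz in each coordinate. It is odd, because changing the sign of these coordinates exchanges the two terms. So it has mean zero, and Lemma~\ref{lem:conc} and \eqref{eq:diff} give $\E_Ue^{t\Delta}\leq\exp(Kt^2\beta^2\eps^2RL)$ for all real $t$. By \eqref{eq:entropy} and the usual bound on the maximum of sub-Gaussian variables,
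$$\E_U\max_\tau|\Phi(h^\sA)-\Phi(h)|\leq K\beta\eps\sum_R\big(RL\cdot LR^{-2}\log(2R)\big)^{1/2}\leq K\beta\eps L.$$
This completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:single}]
For $i\geq1$, let $L_i=2^iL_0$ and $\Xi_i=\max_{\tau\in\mathfrak T(L_i)}\Xi_\tau$, ignoring empty classes. For small $\eps_0$, Lemma~\ref{lem:chain} gives $\E_U\Xi_i\leq c_1gL_i/16$. The function $\Xi_i$ is $4\beta\eps$-Lipschitz in each coordinate, and $|U|=(3\ell r_0)^dk2^{dj}\leq KL_0^2$. By Lemma~\ref{lem:conc} and Chebyshev's inequality, the event $\Xi_i>c_1gL_i/8$ has probability at most $K\eps^24^{-i}$, given the field off $U$.

So with conditional probability at least $1/2$, every Peierls triple satisfies $\Xi_\tau\leq c_1g|\sS|/4$. On this event, Lemmas~\ref{lem:geom}, \ref{lem:flip} and~\ref{lem:chain} give, for large $a$,
$$\rho_h(\sB_1,\dots,\sB_k\text{ are critical})\leq\sum_{L\geq\lceil L_0\rceil}\ell^{CL}e^{-3c_1gL/4}\leq e^{-c_1gL_0/4}.$$
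Off this event, the logarithm of the left side is at most $0$. Its conditional mean is therefore at most $-c_1gL_0/8$. This is the proposition with $c_2=c_1/64$.
\end{proof}

\section{Proof of Theorem~\ref{thm:field}}\label{sec:field}

It suffices to prove \eqref{eq:main3}. Letting $n\to\infty$ then shows that $\mu^+_{H+\eps h}=\mu^-_{H+\eps h}$ almost surely, which is uniqueness. The bound \eqref{eq:main2} follows as in Section~\ref{sec:overview}, and the case $H<0$ follows by symmetry. Let $H_0$ be the constant $\eps_0$ of Proposition~\ref{prop:main} for $T_1=T$, and let $\eps\leq H_0$.

\smallskip\noindent\emph{The case $0<H\leq H_0$.} Magnetizations are derivatives of the logarithm of the partition function, so
$$\int_0^H\sum_{x\in\Lambda_N}\big(\av{\sigma_x}^+_{\Lambda_N,t+\eps h}-\av{\sigma_x}^-_{\Lambda_N,t+\eps h}\big)\,dt\leq4|\partial\Lambda_N|.$$
Take expectations, divide by $|\Lambda_N|$ and let $N\to\infty$. This shows that for some $t\in(0,H)$ we have $\mu^-_{t+\eps h}=\mu^+_{t+\eps h}$ almost surely. By monotonicity in the field, $\mu^-_{H+\eps h}$ almost surely dominates $\mu^+_{\eps h}$.

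Fix $n$, and let $N>n$ and $x\in\Lambda_n$. Apply Proposition~\ref{prop:main}, translated to the box $\Lambda_{N-n}(x)$, with $H=0$, $V=\Lambda_N$ and $\sigma'=\sigma''$. It gives
$$\E\big[\av{\sigma_x}^+_{\Lambda_N,\eps h}-\rho_{\Lambda_N,h}[\sigma_x]\big]\leq Ce^{-c(N-n)}.$$
These two measures are stochastically ordered, and the first converges to $\mu^+_{\eps h}$. So the expected total variation distance on $\Lambda_n$ between $\rho_{\Lambda_N,h}$ and $\mu^+_{\eps h}$ tends to $0$ as $N\to\infty$. We can thus couple $\sigma'\sim\mu^-_{H+\eps h}$ and $\sigma''\sim\rho_{\Lambda_N,h}$ so that $\sigma'\geq\sigma''$ on $\Lambda_n$ with probability tending to $1$. Proposition~\ref{prop:main} now gives \eqref{eq:main3}.

\smallskip\noindent\emph{The case $H\geq H_0$.} Here a finite-size criterion of the kind used in \cite{DX,AHP} is enough. Let
$$\delta_R(H,\eps)=\E\big[\av{\sigma_o}^+_{\Lambda_R,H+\eps h}-\av{\sigma_o}^-_{\Lambda_R,H+\eps h}\big].$$
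We claim that
\begin{equation}\label{eq:finite}
(4R+5)^d\,\delta_R<\tfrac12\quad\Longrightarrow\quad\delta_n\leq2^{1-k},\quad\text{where }k=\lfloor n/(2R+2)\rfloor.
\end{equation}
Apply Lemma~\ref{lem:dis} in $\Lambda_n$ with $\eta\equiv-1$. On a disagreement path from $x_1=o$ to $\Lambda_n^c$, let $x_{i+1}$ be the site following the last visit to $\Lambda_{2R+1}(x_i)$. This gives sites $x_1,\dots,x_k$ at mutual distances at least $2R+2$, with $\Lambda_R(x_i)\subset\Lambda_n$, and there are at most $(4R+5)^{dk}$ choices for them. Each $x_i$ is joined to $\Lambda_R(x_i)^c$ by a disagreement path. By monotonicity and Lemma~\ref{lem:dis}, given everything outside $\Lambda_R(x_i)$, this event has probability at most
$\av{\sigma_{x_i}}^+_{\Lambda_R(x_i),H+\eps h}-\av{\sigma_{x_i}}^-_{\Lambda_R(x_i),H+\eps h}$.
These bounds are independent random variables with mean $\delta_R$, and \eqref{eq:finite} follows.

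Ott \cite{Ott} proved that $\delta_R(H,0)$ decays exponentially in $R$ for each $H>0$. Since $\delta_R$ is continuous in $(H,\eps)$, the hypothesis of \eqref{eq:finite} holds with a fixed $R$ in a neighborhood of each point $(H,0)$. It also holds with $R=1$ for all large $H$ and all $\eps\leq1$, because $\av{\sigma_o}^-_{\Lambda_1,H+\eps h}\geq\tanh(\beta(H-|h_o|-2d))$. By compactness, for small $\eps$ finitely many values of $R$ cover all $H\geq H_0$. The left side of \eqref{eq:main3} is at most $\delta_n$, so the proof is complete. \qed

\begin{thebibliography}{99}\small
\bibitem{AHP} M. Aizenman, M. Harel and R. Peled. Exponential decay of correlations in the 2D random field Ising model. \emph{J. Stat. Phys.} 180 (2020).
\bibitem{AW} M. Aizenman and J. Wehr. Rounding effects of quenched randomness on first-order phase transitions. \emph{Comm. Math. Phys.} 130 (1990).
\bibitem{vdB} J. van den Berg. A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet. \emph{Comm. Math. Phys.} 152 (1993).
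\bibitem{Ber} A. Berretti. Some properties of random Ising models. \emph{J. Stat. Phys.} 38 (1985).
\bibitem{Bod} T. Bodineau. Slab percolation for the Ising model. \emph{Probab. Theory Related Fields} 132 (2005).
\bibitem{BK} J. Bricmont and A. Kupiainen. Phase transition in the 3d random field Ising model. \emph{Comm. Math. Phys.} 116 (1988).
\bibitem{CJN} F. Camia, J. Jiang and C. M. Newman. A note on exponential decay in the random field Ising model. \emph{J. Stat. Phys.} 173 (2018).
\bibitem{Cha} J. Chalker. On the lower critical dimensionality of the Ising model in a random field. \emph{J. Phys. C} 16 (1983).
\bibitem{DP} J.-D. Deuschel and A. Pisztora. Surface order large deviations for high-density percolation. \emph{Probab. Theory Related Fields} 104 (1996).
\bibitem{DLX} J. Ding, Y. Liu and A. Xia. Long range order for three-dimensional random field Ising model throughout the entire low temperature regime. arXiv:2209.13998.
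\bibitem{DSS} J. Ding, J. Song and R. Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields} 186 (2023).
\bibitem{DX} J. Ding and J. Xia. Exponential decay of correlations in the two-dimensional random field Ising model. \emph{Invent. Math.} 224 (2021).
\bibitem{DZ} J. Ding and Z. Zhuang. Long range order for random field Ising and Potts models. arXiv:2110.04531.
\bibitem{DGR} H. Duminil-Copin, S. Goswami and A. Raoufi. Exponential decay of truncated correlations for the Ising model in any dimension for all but the critical temperature. \emph{Comm. Math. Phys.} 374 (2020).
\bibitem{FFS} D. S. Fisher, J. Fr\"ohlich and T. Spencer. The Ising model in a random magnetic field. \emph{J. Stat. Phys.} 34 (1984).
\bibitem{FI} J. Fr\"ohlich and J. Z. Imbrie. Improved perturbation expansion for disordered systems: beating Griffiths singularities. \emph{Comm. Math. Phys.} 96 (1984).
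\bibitem{Gri} G. Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.
\bibitem{Imb} J. Z. Imbrie. The ground state of the three-dimensional random-field Ising model. \emph{Comm. Math. Phys.} 98 (1985).
\bibitem{IM} Y. Imry and S.-K. Ma. Random-field instability of the ordered state of continuous symmetry. \emph{Phys. Rev. Lett.} 35 (1975).
\bibitem{Kon} A. Kontorovich. Concentration in unbounded metric spaces and algorithmic stability. \emph{Proc. ICML} (2014).
\bibitem{Ott} S. Ott. Weak mixing and analyticity of the pressure in the Ising model. \emph{Comm. Math. Phys.} 377 (2020).
\bibitem{Pis} A. Pisztora. Surface order large deviations for Ising, Potts and percolation models. \emph{Probab. Theory Related Fields} 104 (1996).
\end{thebibliography}

\end{document}
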